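\documentclass[12pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theoremalpha}{Theorem}
\renewcommand{\thetheoremalpha}{\Alph{theoremalpha}}
\newtheorem{corollaryalpha}[theoremalpha]{Corollary}
\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{exmp}[thm]{Example}
\numberwithin{equation}{section}

\def\C{{\mathbb C}}
\def\N{{\mathbb N}}
\def\Z{{\mathbb Z}}
\def\x{{\mathbf x}}
\def\y{{\mathbf y}}
\def\h{{\mathbf h}}
\def\g{{\mathfrak g}}
\def\t{{\mathfrak t}}
\def\O{{\mathcal O}}
\def\K{{\mathcal K}}
\def\F{{\mathcal F}}
\def\G{{\mathcal G}}
\def\P{{\mathcal P}}
\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Hess}{Hess}
\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\gr}{gr}

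\begin{document}
\title[Syzygies of diagonal ideals]{The nabla operator and syzygies of the ideal defining the diagonal locus of $(\C^2)^n$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $I$ be the ideal of the locus in $(\C^2)^n$ where two points coincide. Its minimal generators are counted by the $q,t$-Catalan number. We determine all bigraded Betti numbers of all powers of $I$, together with the action of the symmetric group. Each irreducible representation occurs in a single homological degree of the minimal free resolution, and its multiplicity is a matrix entry of a power of the operator $\nabla$. For $I$ itself this proves a conjecture of Lee and Li. We also show that the McKay correspondence sends each simple module at the origin to a shifted Cohen--Macaulay sheaf on the Hilbert scheme. The proof maps leading terms of elements of $I^m$ into polynomial rings, where they can be compared with the cohomology of Springer fibers.
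\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $S=\C[x_1,y_1,\dots,x_n,y_n]$, with the symmetric group $S_n$ acting diagonally, and let
$$I=\bigcap_{i<j}(x_i-x_j,\,y_i-y_j).$$
In \cite{H1,H2}, Haiman proved that $I$ is generated by the alternating polynomials, and that the space $I/(\x,\y)I=\Tor_0^S(I,\C)$ of minimal generators has Hilbert series
$$C_n(q,t)=\langle\nabla e_n,e_n\rangle .$$
This is the $q,t$-Catalan number of Garsia and Haiman \cite{GH}. Here $\nabla$ is the operator on symmetric functions studied in \cite{BGHT}. Lee and Li \cite{LL1} constructed explicit minimal generators in degrees close to $\binom n2$.

The next problem is to count the relations among the generators, and then the higher syzygies. In \cite{LL2}, Lee and Li conjectured a formula for all of these numbers. We prove their formula, in an equivariant form and for every power of $I$.

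Regard a partition $\lambda$ as a set of cells $(i,j)$, with $i$ the row and $j$ the column, and put
$$b(\lambda)=\#\{(i,j)\in\lambda\mid i>j\},\qquad d(\lambda)=\#\{(i,j)\in\lambda\mid i=j\}.$$
The number $b(\lambda)$ is called the spin of $\lambda$ in \cite{LW}. Let $V_\lambda$ be the irreducible representation of $S_n$ indexed by $\lambda$, let $f^\lambda$ be its dimension, and let $\varepsilon$ be the sign representation.

\begin{theoremalpha}\label{A}
Let $n,m\ge1$ and $\lambda\vdash n$. Then $V_\lambda$ occurs in $\Tor^S_i(I^m,\C)\otimes\varepsilon^m$ only for $i=b(\lambda)$, and its bigraded multiplicity there is
$$(-1)^{b(\lambda)}\langle\nabla^m s_{\lambda'},e_n\rangle .$$
Consequently the Hilbert series of $\Tor_i^S(I^m,\C)$ is
$$(-1)^i\sum_{\lambda\vdash n,\ b(\lambda)=i}f^\lambda\,\langle\nabla^m s_{\lambda'},e_n\rangle .$$
\end{theoremalpha}

For $m=1$ the last formula is the conjecture of \cite{LL2}. Setting $q=t=1$ gives the total Betti numbers. Write $C^{(m)}_k=\frac1{mk+1}\binom{(m+1)k}{k}$ for $k\ge0$, and $C^{(m)}_k=0$ for $k<0$.

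\begin{corollaryalpha}\label{B}
The $i$-th Betti number of $I^m$ is
$$\sum_{\lambda\vdash n,\ b(\lambda)=i}f^\lambda\,\Big|\det\big(C^{(m)}_{\lambda_j-j+k}\big)_{1\le j,k\le\ell(\lambda)}\Big| .$$
\end{corollaryalpha}

Haiman's theorems give the case $i=0$ of Theorem \ref{A}. They also give the alternating sum over $i$ of the multiplicities of $V_\lambda$. Bergeron, Garsia, Haiman and Tesler \cite{BGHT} conjectured that $\nabla^m s_\lambda$ is Schur positive up to sign. Blasiak, Haiman, Morse, Pun and Seelinger \cite{BHMPS} proved this by establishing the nested path formula of Loehr and Warrington \cite{LW}. These results concern Euler characteristics, so they bound the Betti numbers only from below. The new content of Theorem \ref{A} is that nothing cancels. We do not use \cite{BHMPS}, but together with Theorem \ref{A} it expresses every Betti number as a count of lattice path configurations.

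The theorem has a geometric counterpart. Let $H_n$ be the Hilbert scheme of $n$ points in $\C^2$, and let $\P$ be the Procesi bundle on it. By \cite{H2}, the functor
$$\Psi(N)=(\P\otimes^L_SN)^{S_n}$$
is an equivalence from the derived category of equivariant $S$-modules to that of coherent sheaves on $H_n$. We regard $V_\lambda$ as an $S$-module on which all the variables act by zero.

\begin{theoremalpha}\label{C}
The complex $\Psi(V_\lambda)$ has exactly one nonzero homology sheaf $\F_\lambda$. It lies in homological degree $b(\lambda)$ and is Cohen--Macaulay of dimension $n-d(\lambda)$. Moreover $H^i(H_n,\F_\lambda\otimes\O(m))=0$ for all $i>0$ and $m\ge1$.
\end{theoremalpha}

For $\lambda=(n)$ this is Haiman's description of the punctual Hilbert scheme \cite{H2}. Other computations with this equivalence concern tautological bundles \cite{Sc} and sheaves coming from Cherednik algebras \cite{Ma}. Passing to the fibers of $\P$ gives information about the Garsia--Haiman modules.

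\begin{corollaryalpha}\label{D}
Let $S/J$ be a fiber of $\P$, for instance a Garsia--Haiman module. If $V_\lambda$ occurs in $\Tor_i^S(S/J,\C)$, then
$$b(\lambda)\le i\le b(\lambda)+n+d(\lambda).$$
In particular $J$ is generated by representations $V_\lambda$ with at most two rows.
\end{corollaryalpha}

The proof has two parts. The longer one shows that $V_\lambda$ cannot occur for $i<b(\lambda)$. The shorter one excludes $i>b(\lambda)$ by duality on $H_n$.

The first part uses a map resembling one in \cite{LL1}. To detect relations in a quotient of $I$, Lee and Li map it to a polynomial ring and compare leading terms there. Up to sign, their map $\varphi$ substitutes $y_i=x_i(1+\rho_1x_i+\rho_2x_i^2+\cdots)$ into an alternating polynomial, divides by the Vandermonde determinant $\Delta(\x)$, and sets $\x=0$. The last step destroys the module structure, which is what syzygies measure. We divide by $\Delta(\x)^m$, keep the variables $\x$, and record the leading terms with respect to $\y$. By theorems of Goresky, Kottwitz and MacPherson \cite{GKM} and of Kivinen \cite{Ki}, the image of this map is the equivariant cohomology of a Hessenberg variety. Reducing modulo $\y$ amounts to passing to an open subset.

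These open subsets appear, for the affine flag variety, in the work of Carlsson and Mellit \cite{CM}. They conjecture a concentration property like Theorem \ref{A} for a larger module, which we do not treat here. Our main step is to compactify the open subsets over a Quot scheme, degenerate to nilpotent matrices, and obtain a filtration by cohomology rings of Springer fibers. The syzygies of those rings are bounded with the help of a theorem of Kato \cite{Ka}.

In \S2 we fix notation and state the results of Haiman that we need. The map $\varphi$ is the subject of \S3. The two bounds on the homological degree are proved in \S4 and \S5, and the multiplicities are computed in \S6. The appendix lists the Betti numbers for $n\le5$.

\section{Notation}

\begin{itemize}
\item $\N$ contains $0$. For a partition $\lambda$, we write $\lambda'$ for the conjugate and $\ell(\lambda)$ for the number of rows. The trivial representation is $V_{(n)}$. Put $c(\lambda)=b(\lambda)+d(\lambda)$, the number of cells $(i,j)$ with $i\ge j$. For $\lambda\vdash n$ we have $n=b(\lambda')+c(\lambda)$.
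\smallskip

\item $\Delta=\prod_{i<j}(x_i-x_j)$ and $A_n=\C[\x]\rtimes S_n$. Modules over $A_n$ are graded, bounded below, and finite-dimensional in each degree. For such a module $N$, put $\Tor_i(N)=\Tor_i^{\C[\x]}(N,\C)$. This is the homology of the Koszul complex $N\otimes\Lambda^\bullet\C^n$, where $\C^n$ is the permutation representation.
\smallskip

\item $V=\C^n$, $G=GL(V)$ and $\g=\operatorname{End}(V)$. The diagonal torus is $T$, with Lie algebra $\t$, and $H_T^*(\mathrm{pt})=\C[\x]$. An element of $\t$ is \emph{regular} if its entries are distinct. We write $H_*^T$ for equivariant Borel--Moore homology. All coefficients are in $\C$.
\smallskip

\item $\P$ is a vector bundle of $S$-algebras on $H_n$, with an action of $S_n$. We use the following theorems of Haiman \cite{H1,H2}.
\begin{itemize}
\item[(H1)] $I^m=\bigcap_{i<j}(x_i-x_j,y_i-y_j)^m$, and $I^m$ is free over $\C[\y]$.
\item[(H2)] For $m\ge0$ we have $H^0(H_n,\P\otimes\O(m))=I^m\otimes\varepsilon^m$, and the higher cohomology vanishes.
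\item[(H3)] $\P^*\cong\P\otimes\O(-1)\otimes\varepsilon$ as equivariant $\P$-modules.
\item[(H4)] At the monomial ideal indexed by $\mu$, the fiber of $\P$ is the Garsia--Haiman module, whose Frobenius series is the Macdonald polynomial $\tilde H_\mu$. The fiber of $\O(1)$ has as its character the eigenvalue of $\nabla$ on $\tilde H_\mu$.
\end{itemize}
\end{itemize}

\section{The map $\varphi$}

\subsection{Definition and properties of $\varphi$}

Fix $m\ge1$. The \emph{shape} of $\alpha\in\N^n$ is its weakly increasing rearrangement. Order the shapes first by their sum, and then by a total order refining dominance, so that more spread out shapes are larger.

\begin{defn}
Write $f\in S$ as $\sum_\alpha f_\alpha\y^\alpha$ with $f_\alpha\in\C[\x]$. For a shape $\beta$, let $F_\beta$ be the set of $f\in I^m$ that involve only exponents of shape at most $\beta$. Let $\gr_\beta I^m$ be the quotient of $F_\beta$ by the preceding term of this filtration. Put
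$$E_\alpha=\prod_{\alpha_i>\alpha_j}(x_i-x_j)^{\min(\alpha_i-\alpha_j,\,m)},$$
and define
$$\varphi_\beta:\gr_\beta I^m\longrightarrow\bigoplus_{\alpha\in S_n\beta}\C(\x),\qquad
\varphi_\beta(f)=\Big(\frac{E_\alpha f_\alpha}{\Delta^m}\Big)_\alpha .$$
\end{defn}

Let $S_n$ act on the target by $(w\xi)_{w\alpha}=w(\xi_\alpha)$. Since $E_{w\alpha}=w(E_\alpha)$, the map $\varphi_\beta$ is an injective homomorphism of $A_n$-modules on $\gr_\beta I^m\otimes\varepsilon^m$.

To describe its image, fix a regular $a\in\t$. Let $\Hess_{\beta,a}$ be the variety of flags $V_0\subseteq V_1\subseteq\cdots\subseteq V$ with
$$\dim V_k=\#\{i\mid\beta_i\le k\},\qquad aV_k\subseteq V_{k+m}\qquad(k\ge0).$$
It is smooth and projective, and it varies in a smooth family as $a$ runs over the regular elements. Its $T$-fixed points are the coordinate flags, indexed by $\alpha\in S_n\beta$. Hence $H^*_T(\Hess_{\beta,a})$ lies in even degrees and is free over $\C[\x]$. Restriction to the fixed points embeds it in $\bigoplus_\alpha\C[\x]$.

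\begin{lem}\label{image}
The image of $\varphi_\beta$ is $H^*_T(\Hess_{\beta,a})$.
\end{lem}

We illustrate the lemma before proving it.

\begin{exmp}\label{example}
Let $n=3$, $m=1$ and $\beta=(0,0,1)$. Then $\Hess_{\beta,a}$ is the projective plane of all planes $V_0\subset\C^3$. Its equivariant cohomology is $\C[\x,u]/\prod_i(u-x_i)$, where $u=(x_1,x_2,x_3)$. Up to sign, $\varphi_\beta$ sends the determinants with columns $(1,x,y)$ and $(1,x,xy)$ to $1$ and $u$. It sends $y_i\Delta$ to $(u-x_j)(u-x_k)$, where $\{i,j,k\}=\{1,2,3\}$.

So the part of $I/(\y)I$ of $\y$-degree one has the two generators $1$ and $u$. Its relations are the elements $(x_i-x_j)(u-x_k)$. They span a copy of $V_{(2,1)}$, and indeed $b((2,1))=1$.
\end{exmp}

The proof uses an affine Springer fiber. Put $\mathfrak o=\C[[z]]$, and let $\Sp$ be the ind-variety of lattices $L\subset\C((z))^n$ with $z^maL\subseteq L$. Its $T$-fixed points are the lattices $L_\alpha=\bigoplus_i z^{\alpha_i}\mathfrak o$, $\alpha\in\Z^n$. Let $y_i$ act on $\Sp$ by multiplying the $i$-th coordinate by $z$. Let $\Sp_\beta$ be the intersection of $\Sp$ with the orbit $GL_n(\mathfrak o)L_\beta$. A lattice $L$ in this orbit determines the flag
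$$V_k=\{(z^{-k}v)|_{z=0}\mid v\in L\cap z^k\mathfrak o^n\}.$$
We quote two theorems.

\begin{itemize}
\item[(S1)] \cite{GKM} The map $L\mapsto V_\bullet$ makes $\Sp_\beta$ an iterated $T$-equivariant affine space bundle over $\Hess_{\beta,a}$. The same holds for shapes with negative entries, after shifting the index $k$.
\item[(S2)] \cite{Ki} Localization at the fixed points, with $[L_\alpha]\mapsto\y^\alpha$, followed by multiplication by $\Delta^m$, identifies $H_*^T(\Sp)$ with the ideal $\bigcap_{i<j}(x_i-x_j,y_i-y_j)^m$ of $\C[\x,\y^{\pm1}]$.
\end{itemize}

\begin{proof}[Proof of Lemma \ref{image}]
By (S1), each stratum has even homology, free over $\C[\x]$. So the homology of a closed union of strata injects into $H_*^T(\Sp)$, and the quotient is torsion-free. By the localization theorem, the image consists exactly of the elements that involve only the fixed points of that union.

Apply this to $\Sp^+=\{L\in\Sp\mid L\subseteq\mathfrak o^n\}$, and to the closed subset $\Sp^+_{\le\beta}$ formed by the strata of shape at most $\beta$. By (S2) and (H1) we obtain
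\begin{equation}\label{ident}
H_*^T(\Sp^+)=I^m,\qquad H_*^T(\Sp^+_{\le\beta})=F_\beta,\qquad H_*^T(\Sp_\beta)=\gr_\beta I^m .
\end{equation}
As $\Sp_\beta$ is smooth, the last module is $H_T^*(\Sp_\beta)=H_T^*(\Hess_{\beta,a})$.

The tangent space of the orbit at $L_\alpha$ is the sum, over the pairs with $\alpha_i>\alpha_j$, of a copy of $\mathfrak o/z^{\alpha_i-\alpha_j}$ of weight $x_i-x_j$. The tangent space of $\Sp_\beta$ is the part killed by $z^m$, so its Euler class is $E_\alpha$. Thus a cohomology class $\xi$ localizes to $\sum_\alpha(\xi_\alpha/E_\alpha)\y^\alpha$. This says that the identification is given by $\varphi_\beta$.
\end{proof}

\subsection{Relation between $\varphi$ and $I^m/(\y)I^m$}

Put
$$M=\big(I^m/(\y)I^m\big)\otimes\varepsilon^m .$$
By (H1), the sequence $y_1,\dots,y_n$ is regular on $I^m$. Therefore
\begin{equation}\label{reduce}
\Tor_i^S(I^m,\C)\otimes\varepsilon^m=\Tor_i(M).
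\end{equation}
Let $\Omega\subset\Sp^+$ be the open set of lattices contained in none of the lattices $y_i\mathfrak o^n$.

\begin{lem}\label{omega}
The restriction map $I^m=H_*^T(\Sp^+)\to H_*^T(\Omega)$ is surjective, with kernel $(\y)I^m$.
\end{lem}

\begin{proof}
Let $\Omega_j$ be the open set defined by the conditions with $i\le j$. Then $y_j$ maps $\Omega_{j-1}$ isomorphically onto its closed subset $\Omega_{j-1}\setminus\Omega_j$. Suppose that $H_*^T(\Omega_{j-1})=I^m/(y_1,\dots,y_{j-1})I^m$. Multiplication by $y_j$ is injective on this module. The long exact sequence of the pair then gives $H_*^T(\Omega_j)=H_*^T(\Omega_{j-1})/y_jH_*^T(\Omega_{j-1})$.
\end{proof}

A lattice $L\in\Sp_\beta$ lies in $\Omega$ exactly when $V_0$ is contained in no coordinate hyperplane. Since $a$ is regular, this means that $V_0$ generates $V$ under $a$. Let $U_{\beta,a}\subset\Hess_{\beta,a}$ be the open set defined by this condition. Then $\Omega\cap\Sp_\beta$ is the preimage of $U_{\beta,a}$, and
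\begin{equation}\label{strata}
H_*^T(\Omega\cap\Sp_\beta)=H_T^*(U_{\beta,a}).
\end{equation}

\section{The lower bound for the homological degree}

\subsection{Admissible modules and Springer fibers}

\begin{defn}
An $A_n$-module $N$ is \emph{admissible} if $V_\lambda$ occurs in $\Tor_i(N)$ only when $i\ge b(\lambda)$.
\end{defn}

By the long exact sequence, an extension of admissible modules is admissible. So is the cokernel of an injective map between admissible modules. The statement about extensions also applies to infinite filtrations that are finite in each degree.

For $\nu\vdash n$, let $R_\nu$ be the cohomology ring of the variety of complete flags preserved by a nilpotent matrix with Jordan blocks of sizes $\nu_1,\nu_2,\dots$. It is an $A_n$-module, with $x_i$ acting by Chern classes and $S_n$ by the Springer action. Let $R_\nu^\vee$ be the dual vector space, with the transposed action. We use three facts.

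\begin{itemize}
\item[(R1)] \cite{DP,GP} $R_\nu$ is a quotient of $\C[\x]$. It contains $V_\nu$ once, and its other constituents strictly dominate $\nu$. In particular all its constituents have at most $\ell(\nu)$ rows.
\item[(R2)] \cite{GP} As an $A_{n-1}$-module, each nonzero quotient $x_n^{j-1}R_\nu/x_n^jR_\nu$ is isomorphic to $R_\mu$ for some $\mu\vdash n-1$.
\item[(R3)] \cite{Ka} $\Ext^\bullet_{A_n}(R_\nu^\vee,R_\mu)=0$ for $\mu\ne\nu$.
\end{itemize}

\begin{prop}\label{GPprop}
Each $R_\nu$ is admissible.
\end{prop}

\begin{proof}
Self-duality of the Koszul complex gives $\Tor_j(R_\nu^\vee)\cong\Tor_{n-j}(R_\nu)^*\otimes\varepsilon$. Since $n-b(\kappa')=c(\kappa)$, it suffices to prove the following:
\begin{equation}\label{dualbound}
\text{if $V_\kappa$ occurs in $\Tor_j(R_\nu^\vee)$, then $j\le c(\kappa)$.}
\end{equation}
We use induction on $n$; the case $n=0$ is trivial. Put $N=R_\nu^\vee$, and suppose that $V_\kappa$ occurs in $\Tor_j(N)$. Then $\Ext^j_{A_n}(N,V_\kappa)\neq0$.

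By (R1) and descending induction on dominance, $V_\kappa$ lies in the triangulated category generated by the $R_\mu$ with $\mu$ dominating $\kappa$. By (R3), $\nu$ must be one of these $\mu$. Hence all constituents of $N$ have at most $\ell=\ell(\kappa)$ rows.

Let $k=\kappa_\ell$, and let $\kappa^-$ be $\kappa$ without its last row. Then
$$c(\kappa)-c(\kappa^-)=\min(k,\ell).$$
The restriction of $V_\kappa$ to $S_{n-k}\times S_k$ contains $V_{\kappa^-}\otimes V_{(k)}$. So $V_{\kappa^-}$ occurs in the $j$-th homology of
$$(N\otimes\Lambda^\bullet\C^{n-k}\otimes\Lambda^\bullet\C^k)^{S_k}.$$
Filter this complex by the degree in the last factor. We find a $p$ such that $V_{\kappa^-}$ occurs in $\Tor_{j-p}(N_p)$, where $N_p$ is the $A_{n-k}$-module $(N\otimes\Lambda^p\C^k)^{S_k}$.

In particular $N_p\ne0$, so $p\le k$. Every constituent of $\Lambda^p\C^k$ has at least $p$ rows, so also $p\le\ell$.

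Finally, $N_p$ is a direct summand of a sum of copies of the restriction of $N$ to $A_{n-k}$. By (R2), this restriction has a filtration by modules $R_\mu^\vee$. The induction hypothesis gives $j-p\le c(\kappa^-)$, and \eqref{dualbound} follows.
\end{proof}

\subsection{Modules attached to Hessenberg varieties}

\begin{defn}
A \emph{datum} $\h$ consists of integers $0<n_0<\dots<n_p=n$ and a weakly increasing map $h$ from $\{0,\dots,p\}$ to itself. We call $n_0$ the \emph{rank} of $\h$. Let $U_\h$ be the variety of pairs $(s,V_\bullet)$, where $s\in\g$ and $V_0\subset\dots\subset V_p$ is a flag with $\dim V_k=n_k$, such that
$$sV_k\subseteq V_{h(k)}\ \text{ for all }k,\qquad V_0\text{ generates }V\text{ under }s.$$
\end{defn}

\begin{lem}\label{smooth}
The map $U_\h\to\g$, $(s,V_\bullet)\mapsto s$, is smooth.
\end{lem}

\begin{proof}
The source is open in a vector bundle over a flag variety, so it is smooth. At $(s,V_\bullet)$, the image of the differential contains $[\g,s]$, by equivariance. It also contains $\Hom(V,V_0)$, because we may add such a map to $s$ and keep the flag.

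Let $\eta\in\g$ be orthogonal to both spaces under the trace form. Then $\eta$ commutes with $s$ and vanishes on $V_0$. Since $V_0$ generates $V$, we get $\eta=0$.
\end{proof}

Let $\pi:\tilde\g\to\g$ be the Grothendieck--Springer map. Thus $\tilde\g$ consists of the pairs of a matrix $s$ and a complete flag preserved by $s$. Taking the eigenvalues in the order given by the flag defines a smooth map $\tilde\g\to\t$.

The algebra $A_n$ acts on $\G=R\pi_*\C$ by graded endomorphisms in the $G$-equivariant derived category \cite{Lu}. The $x_i$ act by the Chern classes of the flag. Over the regular semisimple locus, $S_n$ acts by deck transformations. The stalk of $\G$ at a nilpotent matrix of type $\nu$ is the $A_n$-module $R_\nu$.

For a $G$-variety $W$ with an equivariant map to $\g$, put $\tilde W=W\times_\g\tilde\g$. For $D\subseteq\t$, let $\tilde W_D$ be the part of $\tilde W$ lying over $D$. Then $H^*_G(\tilde W)=H^*_G(W,\G)$ is an $A_n$-module, functorially in $W$. Define
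$$N_\h=H^*_G(\tilde U_\h).$$

\begin{prop}\label{Hess}
Let $\h$ be a datum of rank $d$.

{\rm(i)} If $D\subseteq\t$ is a point or a contractible open set, then the restriction $N_\h\to H^*_G(\tilde U_{\h,D})$ is bijective.

{\rm(ii)} For each $a\in\t$, the mixed Hodge structure on $H^k_G(\tilde U_{\h,a})$ is pure of weight $k$.

{\rm(iii)} The module $N_\h$ is admissible, and its constituents have at most $d$ rows.
\end{prop}

\begin{proof}
\emph{Step 1: a projective family.}
Put $E=\C^d$ and $G'=GL(E)$. Let $W$ be the variety of triples $(s,V_\bullet,\iota)$, where $(s,V_\bullet)\in U_\h$ and $\iota:E\to V_0$ is a linear map whose image generates $V$ under $s$. We do not require $\iota$ to be injective. As $W$ is open in a vector bundle over $U_\h$, it is smooth over $\g$.

The group $G$ acts freely on $W$. Put $X=W/G$ and $Y=\tilde W/G$. The pair $(s,\iota)$ presents $V$ as a quotient $E[z]/L$, with $z$ acting as $s$. This maps $X$ and $Y$ to the Quot scheme of length $n$ quotients of $E[z]$, which is projective over the symmetric power of the affine line. Both $X$ and $Y$ are closed in flag bundles over the Quot scheme.

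Therefore $Y\to\t$ is projective, and it is smooth by Lemma \ref{smooth}. For $D$ as in (i), we conclude that
\begin{equation}\label{constant}
H^*(Y)=H^*(Y_D),\qquad H^*_{G'}(Y)=H^*_{G'}(Y_D).
\end{equation}

\emph{Step 2: $H^*(Y)$ has a filtration by modules $R_\nu$ with $\ell(\nu)\le d$.}
We may replace $Y$ by the smooth projective variety $Y_0$, on which $s$ is nilpotent. Let $X_\nu\subset X$ and $Y_\nu\subset Y_0$ be the loci where $s$ has Jordan type $\nu$. They are empty unless $\ell(\nu)\le d$, since $V$ is generated by $d$ vectors.

Let $\tau\in\C^*$ act on $Y_0$ by multiplying $s$ by $\tau$. On the Quot scheme this replaces $L$ by $\{g(z/\tau)\mid g\in L\}$. As $\tau\to\infty$, the limit is the submodule spanned by the lowest order terms of the elements of $L$. Passing to this limit does not change the numbers
$$\dim E[z]/(L+z^kE[z])=\dim V/s^kV,$$
so it preserves the Jordan type. The type is also locally constant on the fixed locus, where $L$ is graded. Hence each $Y_\nu$ is a union of pieces of the Bia{\l}ynicki-Birula decomposition of $Y_0$ \cite{BB}.

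The total dimensions of the compactly supported cohomology of these pieces add up to $\dim H^*(Y_0)$. Thus $\sum_\nu\dim H^*_c(Y_\nu)\le\dim H^*(Y_0)$. It follows that all connecting maps vanish in the long exact sequences of the stratification by Jordan type. These sequences are $A_n$-linear, so $H^*(Y_0)$ has a filtration by the modules
$$H_c^*(Y_\nu)=H_c^*(X_\nu,\G).$$

The map $Y_\nu\to X_\nu$ is a bundle of Springer fibers. By (R1), the cohomology of a fiber is generated by the global classes $x_i$. So the cohomology sheaves of $\G$ are constant on $X_\nu$, and the Leray spectral sequence with compact supports degenerates. The algebra $A_n$ acts on this spectral sequence, because it acts on $\G$. We obtain a filtration of $H_c^*(Y_\nu)$ by the modules $H_c^k(X_\nu)\otimes R_\nu$, with $A_n$ acting on the second factor.

\emph{Step 3: the equivariant cohomology of $Y$.}
Since $Y_0$ is smooth and projective, $H^*_{G'}(Y)$ is free over $H^*(BG')$, and its quotient by the augmentation ideal is $H^*(Y)$. The action of $H^*(BG')$ commutes with $A_n$. Filtering by powers of the augmentation ideal and applying Step 2 and Proposition \ref{GPprop}, we see that
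$$H^*_{G\times G'}(\tilde W)=H^*_{G'}(Y)$$
is admissible. By (R1), its constituents have at most $d$ rows. Moreover $H^*_{G'}(Y_a)$ is pure for every $a$.

\emph{Step 4: removing the boundary.}
For $1\le r\le d$, let $W^r$ and $W^{\ge r}$ be the loci where $\iota$ has rank $r$ and rank at least $r$. Then $W^{\ge1}=W$, and $W^d$ is a principal $G'$-bundle over $U_\h$.

For $r<d$, let $\h(r)$ be the datum obtained from $\h$ by inserting a subspace $V'\subset V_0$ of dimension $r$ at the beginning of the flag. The condition imposed on it is $sV'\subseteq V_{h(0)}$, which is automatic. Setting $V'=\iota E$ maps $W^r$ onto $U_{\h(r)}$.

Fix $K\subset E$ of dimension $d-r$. The locus where $\ker\iota=K$ is a principal $GL(E/K)$-bundle over $U_{\h(r)}$. The variety $W^r$ is induced from this locus along the parabolic subgroup of $G'$ preserving $K$. The unipotent radical and the factor $GL(K)$ act trivially on the locus. Therefore
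$$H^*_{G\times G'}(\tilde W^r)=N_{\h(r)}\otimes H^*(BGL(K)).$$

The normal bundle of $W^r$ is $\Hom(K,V_0/V')$. The component of its Euler class in $H^0\otimes H^*(BGL(K))$ is, up to sign, a power of the top Chern class of $K$. So the Euler class is not a zero divisor. As in \cite{AB}, the Gysin sequence then breaks into short exact sequences
\begin{equation}\label{gysin}
0\to N_{\h(r)}\otimes H^*(BGL(K))\to H^*_{G\times G'}(\tilde W^{\ge r})\to H^*_{G\times G'}(\tilde W^{\ge r+1})\to0,
\end{equation}
with a degree shift in the first term.

Both $W^r$ and $W^{\ge r}$ are smooth over $\g$, by Lemma \ref{smooth}. So the Gysin map is natural in the complex pulled back from $\g$, and \eqref{gysin} is $A_n$-linear. For the same reason there is such a sequence over each $D$ as in (i), compatible with restriction.

We now use induction on $d$. Apply \eqref{gysin} for $r=1,\dots,d-1$; the last quotient is $N_\h$. Part (i) follows from \eqref{constant} and the five lemma. Part (ii) and the bound on the rows hold because we are taking quotients of the modules of Step 3. At each stage we take the cokernel of an injective map between admissible modules, so $N_\h$ is admissible.
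\end{proof}

\subsection{Proof of the lower bound}

If a shape $\beta$ has no entry equal to $0$, then $U_{\beta,a}$ is empty. It is also empty if two consecutive entries of $\beta$ differ by more than $m$, since some $V_k\ne V$ is then stable under $a$. Call the remaining shapes \emph{relevant}.

For a relevant shape, deleting repetitions from the flag gives a datum $\h(\beta)$. Its rank is the number of zeros in $\beta$. For regular $a$ we have $\tilde U_{\h(\beta),a}=G\times_TU_{\beta,a}$. Hence Proposition \ref{Hess}(i) identifies $N_{\h(\beta)}$ with $H_T^*(U_{\beta,a})$.

\begin{lem}\label{surj}
The restriction $H_T^*(\Hess_{\beta,a})\to H_T^*(U_{\beta,a})=N_{\h(\beta)}$ is a surjective homomorphism of $A_n$-modules.
\end{lem}

\begin{proof}
For a smooth variety, the weight $k$ part of $H^k$ is the image of the cohomology of any smooth projective compactification \cite{De}. Apply this to the finite-dimensional approximations of the Borel construction. By Proposition \ref{Hess}(ii), the restriction is surjective. It is clearly $\C[\x]$-linear.

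Let $w\in S_n$. Join $a$ to $wa$ inside a contractible open set $D$ of regular elements. The permutation matrix $\dot w$ maps $\Hess_{\beta,a}$ to $\Hess_{\beta,wa}$, and $U_{\beta,a}$ to $U_{\beta,wa}$. Parallel transport in $D$ does not change the restrictions of a class to the fixed points. So $w$ acts on $H_T^*(\Hess_{\beta,a})$ as $\dot w$ followed by transport from $wa$ back to $a$.

The same description holds on $N_{\h(\beta)}$. Indeed, $\dot w$ is the deck transformation, and by Proposition \ref{Hess}(i) transport in $D$ is the identity of $N_{\h(\beta)}$. Restriction to the open subfamily over $D$ commutes with both operations.
\end{proof}

\begin{prop}\label{layers}
The $A_n$-module $M$ has a finite filtration whose quotients are, up to degree shifts, the modules $N_{\h(\beta)}$ for the relevant shapes $\beta$.
\end{prop}

\begin{proof}
By \eqref{strata} and Lemma \ref{surj}, all strata $\Omega\cap\Sp_\beta$ have even homology. So the modules $H_*^T(\Omega\cap\Sp^+_{\le\beta})$ filter $H_*^T(\Omega)$, with quotients $H_T^*(U_{\beta,a})$.

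Restriction from $\Sp^+$ to $\Omega$ respects the filtrations, and it is surjective on each quotient by Lemma \ref{surj}. By \eqref{ident} and Lemma \ref{omega}, the filtration of $H_*^T(\Omega)$ is therefore the image in $M$ of the filtration $F_\beta$. In particular it is stable under $A_n$.

Thus $\gr_\beta M$ and $N_{\h(\beta)}$ are quotients of $\gr_\beta I^m\otimes\varepsilon^m=H_T^*(\Hess_{\beta,a})$ by the same subspace. Both quotient maps are $A_n$-linear, so the two modules are isomorphic.
\end{proof}

\begin{thm}\label{lower}
Let $m\ge1$ and $\lambda\vdash n$.

{\rm(i)} $V_\lambda$ does not occur in $\Tor_i^S(I^m,\C)\otimes\varepsilon^m$ for $i<b(\lambda)$.

{\rm(ii)} Its total multiplicity in $\Tor_\bullet^S(I^m,\C)\otimes\varepsilon^m$ is at most $\gamma_n(m+1)^{n-d(\lambda)}$, where $\gamma_n$ depends only on $n$.
\end{thm}

\begin{proof}
Part (i) follows from \eqref{reduce} and Propositions \ref{layers} and \ref{Hess}(iii).

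For (ii), suppose that $V_\lambda$ occurs in $\Tor_i(N_\h)$, where $\h$ has rank $d$. Then it occurs in $V_\kappa\otimes\Lambda^i\C^n$ for some $\kappa$ with at most $d$ rows. The representation $\Lambda^i\C^n$ is induced from $\varepsilon\otimes1$ on $S_i\times S_{n-i}$. So $s_\lambda$ occurs in a product $s_\mu s_\nu$, where $\mu$ has at most $d$ columns and $\nu$ has at most $d$ rows. By the Littlewood--Richardson rule, $\lambda_{d+1}\le d$. In other words $d(\lambda)\le d$.

Hence only relevant shapes with at least $d(\lambda)$ zeros contribute, and there are at most $(m+1)^{n-d(\lambda)}$ of them. For fixed $n$ there are only finitely many data. Each $N_{\h(\beta)}$ is finitely generated by Lemma \ref{surj}, so the dimensions of the spaces $\Tor_\bullet(N_{\h(\beta)})$ are bounded independently of $m$ and $\beta$.
\end{proof}

\section{The upper bound for the homological degree}

Let $\K=\P\otimes\Lambda^\bullet(\C^n\oplus\C^n)$ be the Koszul complex of the elements $x_i,y_i$ acting on $\P$. Then $\K^\lambda=\Hom_{S_n}(V_\lambda,\K)$ is a complex of vector bundles representing $\Psi(V_\lambda)$. Its homology is supported on the punctual Hilbert scheme, which is projective. By (H2), its hypercohomology is given by
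\begin{equation}\label{hyper}
\mathbb H^{-i}(H_n,\K^\lambda\otimes\O(m))=\Hom_{S_n}\big(V_\lambda,\Tor_i^S(I^m,\C)\otimes\varepsilon^m\big).
\end{equation}

\begin{proof}[Proof of Theorem \ref{C}]
Write $b=b(\lambda)$ and $d=d(\lambda)$, and let $\mathcal H_i$ be the homology sheaves of $\K^\lambda$. For large $m$, Serre's theorems show that $\mathcal H_i\otimes\O(m)$ is globally generated and that its space of sections is \eqref{hyper}. Theorem \ref{lower}(i) now gives $\mathcal H_i=0$ for $i<b$. Theorem \ref{lower}(ii) bounds the degrees of the Hilbert polynomials, so every $\mathcal H_i$ has support of dimension at most $n-d$. Since $\dim H_n=2n$, the codimension is at least $n+d$.

At any point of $H_n$, replace $\K^\lambda$ by a minimal complex of free modules over the local ring. It has no terms in degrees below $b$.

The top exterior power of $\C^n\oplus\C^n$ is the trivial representation. So (H3) identifies the dual of $\K^\lambda$ with $\K^{\lambda'}\otimes\O(-1)$, degree $i$ corresponding to degree $2n-i$. By the result for $\lambda'$, the minimal complex has no terms in degrees above $2n-b(\lambda')$. Thus it is concentrated in the degrees
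\begin{equation}\label{range}
b\le i\le 2n-b(\lambda')=b+n+d.
\end{equation}

We finish with the usual acyclicity argument. The complex $\K^\lambda$ is not exact, because $\Psi$ is an equivalence. Let $i$ be the largest index with $\mathcal H_i\ne0$, and localize at a generic point of the support of $\mathcal H_i$. The local ring is regular of some dimension $k\ge n+d$, and $\mathcal H_i$ has finite length over it. So the $k$-th Tor of $\mathcal H_i$ with the residue field is nonzero. It survives in the hyper-Tor spectral sequence, since both $i$ and $k$ are maximal. Hence the minimal complex has a nonzero term in degree $i+k$, and \eqref{range} forces $i=b$.

So $\F_\lambda=\mathcal H_b$ is the only homology sheaf. Its projective dimension is at most $n+d$ by \eqref{range}, and its support has codimension at least $n+d$. Therefore it is Cohen--Macaulay of dimension $n-d$.

Now \eqref{hyper} becomes
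\begin{equation}\label{final}
H^{b-i}(H_n,\F_\lambda\otimes\O(m))=\Hom_{S_n}\big(V_\lambda,\Tor_i^S(I^m,\C)\otimes\varepsilon^m\big).
\end{equation}
For $m\ge1$ the right side vanishes when $i<b$, by Theorem \ref{lower}(i). This is the last assertion of the theorem.
\end{proof}

\begin{proof}[Proof of Corollary \ref{D}]
The fiber of $\K$ at a point of $H_n$ is the Koszul complex of $S/J$. So the inequalities follow from \eqref{range}. The minimal generators of $J$ span $\Tor_1^S(S/J,\C)$, and $b(\lambda)\le1$ holds only when $\lambda$ has at most two rows.
\end{proof}

\section{The Betti numbers of $I^m$}

\begin{proof}[Proof of Theorem \ref{A}]
The left side of \eqref{final} vanishes for $i>b(\lambda)$. Together with Theorem \ref{lower}(i), this shows that $V_\lambda$ occurs only for $i=b(\lambda)$. Its multiplicity is therefore $(-1)^{b(\lambda)}$ times an Euler characteristic, which we now compute.

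Let $\Theta$ be the automorphism $p_k\mapsto(1-q^k)(1-t^k)p_k$ of the ring of symmetric functions, and let $\omega$ be the usual involution. Both are self-adjoint for the Hall product. The polynomials $\tilde H_\mu$ are orthogonal for the symmetric form
$$\langle f,g\rangle_*=\langle\Theta f,\omega g\rangle,$$
so $\nabla$ is self-adjoint for this form \cite{BGHT}.

Let $\Phi_m$ be the Frobenius series of $I^m\otimes\varepsilon^m$. By (H2), (H4) and localization at the monomial ideals, $\Phi_m=\nabla^m\Phi_0$. By the Koszul complex, $\Theta\Phi_m$ is the alternating sum of the Frobenius series of the spaces $\Tor_i^S(I^m,\C)\otimes\varepsilon^m$. In particular $\Theta\Phi_0=h_n$. Hence
$$\langle\Theta\Phi_m,s_\lambda\rangle=\langle\nabla^m\Phi_0,s_{\lambda'}\rangle_*
=\langle\Phi_0,\nabla^ms_{\lambda'}\rangle_*
=\langle h_n,\omega\nabla^ms_{\lambda'}\rangle
=\langle\nabla^ms_{\lambda'},e_n\rangle,$$
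as required.
\end{proof}

\begin{proof}[Proof of Corollary \ref{B}]
At $q=t=1$ the operator $\nabla$ is multiplicative, and $\langle\nabla^me_k,e_k\rangle=C_k^{(m)}$ \cite{GH,BGHT}. So the map $f\mapsto\langle\nabla^mf,e_{\deg f}\rangle$ is a ring homomorphism sending $e_k$ to $C_k^{(m)}$. Apply it to the Jacobi--Trudi formula $s_{\lambda'}=\det(e_{\lambda_j-j+k})$ and use Theorem \ref{A}.
\end{proof}

\section{Appendix}

\subsection{Table of the Betti numbers of $I$ for $n\le5$}

The following values are given by Corollary \ref{B} with $m=1$.
$$\begin{array}{c|ccccc}
 & i=0&i=1&i=2&i=3&i=4\\ \hline
n=2&2&1\\
n=3&5&6&2\\
n=4&14&29&21&5\\
n=5&42&132&153&76&14
\end{array}$$
For example, when $n=4$ the space $\Tor_1^S(I,\C)\otimes\varepsilon$ consists of nine copies of $V_{(3,1)}$ and one copy of $V_{(2,2)}$.

\end{document}
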